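\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ex}[thm]{Example}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Lb}{\mathfrak{b}}
\newcommand{\Lg}{\mathfrak{g}}
\newcommand{\Lh}{\mathfrak{h}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\Lq}{\mathfrak{q}}
\newcommand{\Ls}{\mathfrak{s}}
\newcommand{\Lt}{\mathfrak{t}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\om}{\omega}
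\newcommand{\ra}{\rightarrow}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The weak Gelfand--Kirillov conjecture]{Prehomogeneous modules and the weak Gelfand--Kirillov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Gelfand--Kirillov conjecture remains false if one is allowed to extend the center. Starting from an \'etale
module, we construct a complex algebraic Lie algebra of dimension $44$ whose enveloping field does not become a Weyl field, not even
stably, over any extension of its center. In the positive direction we prove the original conjecture for all Frobenius Lie algebras.
We also show that the enveloping field of every complex algebraic Lie algebra becomes, over the algebraic closure of its center,
the skew field of differential operators on a unirational variety.
\end{abstract}

\maketitle

\section{Introduction}

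The enveloping algebra of a finite-dimensional Lie algebra $\Lg$ has a skew field of fractions $D(\Lg)$, the {\em enveloping field}
of $\Lg$. The {\em Weyl field} $D_n(F)$ is the skew field of fractions of the Weyl algebra $A_n(F)$ over a field $F$.
In $1966$ Gelfand and Kirillov \cite{GK1} conjectured that for every complex algebraic Lie algebra $\Lg$ one has
$D(\Lg)\cong D_n(Z)$, where $Z$ is a purely transcendental extension of $\C$. \\[0.2cm]
They verified this for $\mathfrak{gl}_n$, $\mathfrak{sl}_n$ and nilpotent Lie algebras. The solvable case was settled by
Borho, Joseph and McConnell \cite{BGR,JOS,MCC}. Nghiem \cite{NGH} treated several series of semidirect products, and
Alev, Ooms and Van den Bergh \cite{AO2} all algebraic Lie algebras of dimension at most $8$. Ooms \cite{OOM} proved the conjecture for a
class of Frobenius Lie algebras which are semidirect products with an abelian ideal of half the dimension. \\[0.2cm]
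In general the conjecture is false. Alev, Ooms and Van den Bergh \cite{AO1} found counterexamples of the form $\Ls\ltimes V^*$,
where $\Ls$ is the Lie algebra of a non-special semisimple group acting generically freely on $V$. Later Premet \cite{PRE} disproved
it for the simple Lie algebras of types $B_n$ with $n\ge 3$, $D_n$ with $n\ge 4$, $E_6$, $E_7$, $E_8$ and $F_4$. \\[0.2cm]
All these counterexamples disappear after a finite extension of the center. For semisimple Lie algebras this is a theorem of
Gelfand and Kirillov \cite{GK2} from $1969$, and for the examples in \cite{AO1} it holds because a connected complex linear group
is a rational variety. The assertion that the enveloping field of {\em every} complex algebraic Lie algebra becomes a Weyl field after
a finite extension of its center will be called the {\em weak Gelfand--Kirillov conjecture}. As far as we know it has remained open,
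and so has the original conjecture for arbitrary Frobenius Lie algebras. We disprove the first statement and prove the second. \\[0.2cm]
Our approach has a point in common with the work of Burde and Moens \cite{BUM}. They decide whether a Lie algebra is a sum of two
semisimple subalgebras by viewing its radical as a module and asking whether this module is prehomogeneous. We ask the same
question about the duals of abelian ideals. For a Frobenius Lie algebra these modules are prehomogeneous, so that their generic orbits
are open in vector spaces, and hence rational. For the counterexample we take the \'etale module attached to the decomposition
of $\mathfrak{gl}_3$ into $\mathfrak{so}_3$ and a Borel subalgebra. We restrict four copies of it to a subalgebra whose generic
orbits are no longer open, and no longer rational. The classification results used in \cite{BUM} are not needed here. \\[0.2cm]
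In section $2$ we remove abelian and Heisenberg ideals from a Lie algebra without changing its enveloping field. These two reduction
steps are classical, and versions of them appear in \cite{NGH,SAD,YAK}. We carry them out for the enveloping field and the
Poisson field at the same time. This yields the Gelfand--Kirillov conjecture for Frobenius Lie algebras, see
Theorem $\ref{frob}$. \\[0.2cm]
Section $3$ contains the counterexample, see Theorem $\ref{main}$. The obstruction is an unramified Brauer class of the kind
used by Saltman \cite{SAL}, Bogomolov \cite{BOG}, and Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. It is transferred to the
skew field by reduction modulo $p$. This method is due to Premet \cite{PRE}, and Tikaradze \cite{TIK} applied it to differential
operators on quotients by finite groups. What is new is that an irrational variety occurs as the {\em generic} orbit of a
linear action of a connected group. In section $4$ we prove a corrected form of the weak conjecture for all complex algebraic
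Lie algebras, see Theorem $\ref{general}$. It shows that, stably, the irrationality of the generic coadjoint orbit is the only
possible obstruction.

\section{Enveloping fields and prehomogeneous modules}

In this section $k$ is a field of characteristic zero. All Lie algebras are finite-dimensional over their field of definition.
Let $E/F$ be a finitely generated extension of fields of characteristic zero with transcendence basis $y_1,\ldots ,y_d$.
We write $D(E/F)$ for the skew field of fractions of the ring $E[\partial/\partial y_1,\ldots ,\partial/\partial y_d]$ of
differential operators. If $E/F$ is purely transcendental, then $D(E/F)\cong D_d(F)$. We call $E/F$ {\em stably rational} if
$E(w_1,\ldots ,w_m)/F$ is purely transcendental for some $m$.

\begin{defi}
A $\Lg$-module $V$ is {\em prehomogeneous} if the map $\Lg\ra V$, $x\mapsto x\cdot v$ is surjective for some $v\in V$,
and {\em \'etale} if this map is bijective for some $v$. The Lie algebra $\Lg$ is {\em Frobenius} if its coadjoint module is \'etale.
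\end{defi}

A nonzero semisimple Lie algebra has no \'etale module, see Proposition $2.5$ in \cite{BUM}. In particular it is not Frobenius. \\[0.2cm]
Inverting the polynomial functions on the dual of an abelian ideal leads from Lie algebras to the following
Lie--Rinehart algebras.

\begin{defi}
Let $K$ be a finitely generated extension of $k$. An {\em algebroid} over $K/k$ is a finite-dimensional $K$-vector space $L$ with a
$k$-bilinear Lie bracket, a $K$-linear Lie homomorphism $\rho\colon L\ra \Der_k(K)$ and an element $e\ne 0$, such that $[e,L]=0$ and
\[
[x,cy]=c[x,y]+\rho(x)(c)\,y \qquad (x,y\in L,\; c\in K).
\]
The kernel $\Lh$ of $\rho$ is a Lie algebra over $K$ containing $e$. It is called the {\em isotropy algebra} of $L$.
\end{defi}

Let $U(L)$ be the enveloping algebra of the Lie--Rinehart algebra $L$ modulo $e-1$, and let $S(L)=\Sym_K(L)/(e-1)$.
The latter is a Poisson algebra with $\{x,y\}=[x,y]$, $\{x,c\}=\rho(x)(c)$ and $\{K,K\}=0$. By the Poincar\'e--Birkhoff--Witt theorem
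of Rinehart \cite{RIN}, the ordered monomials in a basis of $L$ modulo $Ke$ form a $K$-basis of $U(L)$, and $U(L)$ is a noetherian
domain. We put
\[
D(L)=\Frac U(L),\qquad P(L)=\Frac S(L).
\]
For $K=k$ and $L=\Lg\oplus ke$ these are $D(\Lg)$ and the Poisson field $k(\Lg^*)$. \\[0.2cm]
We call $P(L)$ {\em nondegenerate} if the matrix of the brackets of a transcendence basis over $k$ is invertible. The inverse matrix then
defines a closed rational $2$-form, the {\em symplectic form}. A form is called {\em exact} if it is the differential of a rational form.

\begin{lem}\label{nondeg}
Suppose that $P(L)$ is nondegenerate. Then $\rho$ is surjective. If moreover $\Lh=Ke\oplus \Ls$ for a subalgebra $\Ls$,
then $\Ls$ is Frobenius.
\end{lem}

\begin{proof}
Choose a transcendence basis $y_1,\ldots ,y_m$ of $K$, a basis $x_1,\ldots ,x_r$ of $L$ modulo $\Lh$, and a basis $(u_i)$ of $\Lh$
modulo $Ke$. Together they form a transcendence basis of $P(L)$, and $r\le m$. In the matrix of brackets, the $m$ rows of the $y_j$
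vanish outside the $r$ columns of the $x_i$. Hence $r=m$, and the determinant equals
$\det (\rho(x_i)y_j)^2\cdot \det ([u_i,u_j])$. Taking the $u_i$ in $\Ls$ gives the second claim.
\end{proof}

\begin{lem}\label{twisted}
Let $L$ be an algebroid with $\Lh=Ke$, and let $Z\subseteq K$ be the subfield annihilated by $\rho(L)$.
\begin{itemize}
\item[(1)] The field $Z$ is the center of $D(L)$ and the Poisson center of $P(L)$. It is algebraically closed in $K$.
\item[(2)] If $P(L)$ is nondegenerate with exact symplectic form, then $D(L)\cong D(K/k)$.
\end{itemize}
\end{lem}

\begin{proof}
Choose a basis $x_1,\ldots ,x_r$ of $L$ modulo $Ke$ and $y_1,\ldots ,y_r\in K$ with $\rho(x_i)y_j=\delta_{ij}$. The bracket with
$y_j$ acts as $\partial/\partial x_j$, both on $P(L)=K(x_1,\ldots ,x_r)$ and on ordered polynomials in $U(L)$.
So the centers of $P(L)$ and $U(L)$ lie in $K$ and are equal to $Z$. It also follows that $U(L)$ is simple. If $z$ is central in $D(L)$,
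then $\{u\in U(L)\mid zu\in U(L)\}$ is a nonzero two-sided ideal, so that $z\in U(L)$. Finally, a derivation which annihilates $Z$
annihilates every element algebraic over $Z$. This proves $(1)$. \\[0.2cm]
In $(2)$ the $y_j$ form a transcendence basis of $K$ by Lemma $\ref{nondeg}$, and $[x_i,x_j]=b_{ij}e$ with $b_{ij}\in K$.
Let $\beta=\sum_{i<j}b_{ij}\,dy_i\wedge dy_j$. Up to sign the symplectic form is $\sum_i dx_i\wedge dy_i\pm \beta$. Write it as $d\theta$, and
substitute for the $x_i$ elements of $k$ at which $\theta$ is defined. This shows that $\beta$ is exact over $K$. After adding suitable
elements of $Ke$ to the $x_i$, we therefore have $[x_i,x_j]=0$. Then $U(L)$ is the ring of differential operators of $K/k$.
\end{proof}

We say that an algebroid $L'$ over $K'/k$ is a {\em reduction} of $L$ if $K'/K$ is purely transcendental and there are
$k$-isomorphisms $D(L)\cong D(L')$ of skew fields and $P(L)\cong P(L')$ of Poisson fields.

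\begin{lem}\label{abelian}
Let $Ke\subsetneq \La\subseteq \Lh$ be an abelian subalgebra with $[L,\La]\subseteq \La$. Then $L$ has a reduction
whose isotropy algebra has dimension at most $\dim (\Lh)-\dim (\La)+1$.
\end{lem}

\begin{proof}
Let $R=\Sym_K(\La)/(e-1)$ and $K'=\Frac R$. The maps $\rho(x)$ and $\ad(x)$ define a derivation of $K'$, which depends $K$-linearly
on $x\in L$ because $\rho(\La)=0$. This makes $K'\otimes_K L$ an algebroid over $K'/k$. The kernel $I$ of the multiplication map
$K'\otimes_K \La\ra K'$ is an ideal of it. It acts trivially on $K'$ and does not contain $e$. So $L'=(K'\otimes_K L)/I$ is an
algebroid, and its isotropy algebra lies in $(K'\otimes_K\Lh)/I$. The ordered monomials in a basis of $L$ modulo $\La$ form an
$R$-basis of $U(L)$ and a $K'$-basis of $U(L')$. Hence $U(L)$ embeds in $U(L')$, and both have the same skew field of fractions.
The same argument applies to $S(L)$ and $S(L')$.
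\end{proof}

The next example explains the role of prehomogeneous modules. It underlies the results of \cite{AO1} and \cite{OOM}.

\begin{ex}\label{semi}
Let $\Lg=\Lq\ltimes V^*$ for a $\Lq$-module $V$, and $K=k(V)$. Applying Lemma $\ref{abelian}$ to $\La=V^*\oplus ke$ gives the algebroid
$(K\otimes \Lq)\oplus Ke$, where $\rho$ is the action by vector fields. Here $\rho$ is surjective if and only if $V$ is prehomogeneous.
If $\rho$ maps $K\otimes \Lq$ isomorphically onto $\Der_Z(K)$ for a subfield $Z$, then $D(\Lg)\cong D(K/Z)$.
In particular $D(\Lg)$ is a Weyl field if $V$ is \'etale.
\end{ex}

\begin{lem}\label{heis}
Let $\La\subseteq \Lh$ be a Heisenberg algebra of dimension $2r+1$ with center $Ke$ and $[L,\La]\subseteq \La$. Then $L$ has a
reduction whose isotropy algebra has dimension $\dim (\Lh)-2r$.
\end{lem}

\begin{proof}
Choose a basis $e,p_1,\ldots ,p_r,q_1,\ldots ,q_r$ of $\La$ with $[p_i,q_j]=\delta_{ij}e$ and $[p_i,p_j]=[q_i,q_j]=0$. For $x\in L$
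consider the $K$-linear derivation of $K[p,q]\subseteq S(L)$ with $p_i\mapsto [x,p_i]$ and $q_i\mapsto [x,q_i]$. It preserves the Poisson bracket,
because $[x,e]=0$. So it is the bracket with a unique $f_x\in K[p,q]$ of degree at most two without constant term,
and $x\mapsto f_x$ is $K$-linear. \\[0.2cm]
The elements $x-f_x$ commute with all $p_i,q_i$, and they form a $K$-space $L_0$ of dimension $\dim (L)-2r$ containing $e=1$.
The difference
\[
\{x-f_x,\,y-f_y\}-([x,y]-f_{[x,y]})
\]
lies in $K[p,q]$ and commutes with all $p_i,q_i$, so it lies in $K$. Hence $L_0$ is an algebroid over $K/k$, with isotropy algebra of
dimension $\dim (\Lh)-2r$, and $S(L)=S(L_0)\otimes_k k[p,q]$. \\[0.2cm]
Let $\sigma\colon K[p,q]\ra U(L)$ be the symmetrization. It commutes with the action of $L$, and on polynomials of degree at most two it
turns Poisson brackets into commutators. So the elements $x-\sigma(f_x)$ satisfy the same relations in $U(L)$ as the $x-f_x$ do in $S(L)$.
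Comparing ordered monomials gives $U(L)\cong U(L_0)\otimes_k A_r(k)$. Now take $K'=K(q_1,\ldots ,q_r)$ and
$L'=(K'\otimes_K L_0)\oplus K'p_1\oplus \cdots \oplus K'p_r$.
\end{proof}

\begin{prop}\label{reduce}
Every algebroid has a reduction whose isotropy algebra is the direct sum of the line spanned by $e$ and a semisimple Lie algebra.
\end{prop}

\begin{proof}
We use induction on $\dim (\Lh)$. The Killing form $\langle \, ,\rangle$ of $\Lh$ satisfies
$\rho(x)\langle u,v\rangle=\langle [x,u],v\rangle+\langle u,[x,v]\rangle$ for $x\in L$. Hence $\rad(\Lh)=[\Lh,\Lh]^{\perp}$ is
$L$-stable, and so is its derived series. If $\rad(\Lh)=Ke$, we are done by Levi's theorem. Otherwise let $\La$ be the sum of
$Ke$ and the last term of this series which is not contained in $Ke$. Then $[\La,\La]\subseteq Ke$. If the center of $\La$ is
larger than $Ke$, we apply Lemma $\ref{abelian}$ to this center. If not, we apply Lemma $\ref{heis}$ to $\La$.
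\end{proof}

We can now settle the Frobenius case. The Lie algebra need not be algebraic, and $k$ need not be algebraically closed.

\begin{thm}\label{frob}
Let $\Lg$ be a Frobenius Lie algebra of dimension $2n$ over a field $k$ of characteristic zero. Then $D(\Lg)\cong D_n(k)$.
\end{thm}

\begin{proof}
Since the coadjoint module is \'etale, the Poisson field $k(\Lg^*)$ is nondegenerate. Its bracket is linear, so that the
symplectic form $\om$ has weight one for the Euler vector field $\varepsilon$. Thus $\om=d(\iota_{\varepsilon}\om)$ is exact.
By Proposition $\ref{reduce}$ there is a reduction $L$ of $\Lg\oplus ke$ over a purely transcendental extension $K/k$ with
$\Lh=Ke\oplus \Ls$, where $\Ls$ is semisimple. By Lemma $\ref{nondeg}$ the Lie algebra $\Ls$ has an \'etale module, so $\Ls=0$, and $K$
has transcendence degree $n$. Lemma $\ref{twisted}$ gives $D(\Lg)\cong D(K/k)\cong D_n(k)$.
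\end{proof}

\section{A counterexample to the weak conjecture}

From now on $k=\C$. We will disprove the weak conjecture even in the following stable form.

\begin{defi}
A skew field $D$ with center $F$ is {\em stably Weyl} if $\Frac (D\otimes_F A_m(F))\cong D_n(F)$ for some $m,n\ge 0$.
\end{defi}

Such an isomorphism may be assumed to be $F$-linear, since every automorphism of $F$ extends to $D_n(F)$. \\[0.2cm]
Our building block is the space $M=\mathfrak{sl}_2(\C)\oplus \mathfrak{sl}_2(\C)$. The group $SL_2(\C)$ acts on it by conjugation, and
the group $B$ of invertible triangular $2\times 2$-matrices acts by $(u,v)\mapsto (\alpha u,\,\beta v+\gamma u)$.
This is the action on the first two columns of a $3\times 3$-matrix which comes from the Gram--Schmidt decomposition of
$\mathfrak{gl}_3$. Similar \'etale modules for orthogonal groups appear in \cite{BGM}. Let $\langle u,v\rangle=\frac12 \tr (uv)$, and
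consider the rational functions
\[
a=\langle u,u\rangle,\qquad c=\langle u,v\rangle/a,\qquad b=\langle v-cu,v-cu\rangle
\]
on $M$. They are invariant under $SL_2(\C)$, and $B$ multiplies $a$ by $\alpha^2$ and $b$ by $\beta^2$.

\begin{lem}\label{block}
The module $M$ is \'etale for the Lie algebra of $SL_2(\C)\times B$. There are functions $y,z,u_1,u_2$ with
\[
\C(M)=\C(a,y,z,c,u_1,u_2),\qquad b=z^2-ay^2.
\]
\end{lem}

\begin{proof}
Let $(u,v)$ be a point with $a,b\ne 0$, and suppose that $[x,u]+\alpha u=0$ and $[x,v]+\beta v+\gamma u=0$ for an element
$(x,\alpha,\beta,\gamma)$ of the Lie algebra. Differentiating $a$ and $b$ gives $\alpha=\beta=0$. Then $x\in \C u$, so that $[x,v]$ is
orthogonal to $u$. Hence $\gamma=0$ and $x=0$. Since the Lie algebra and $M$ both have dimension $6$, the module is \'etale. Now write
\[
u=\begin{pmatrix} u_1 & u_2 \cr u_3 & -u_1\end{pmatrix},\qquad v-cu=\begin{pmatrix} v_1 & v_2 \cr v_3 & -v_1\end{pmatrix}.
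\]
Then $a=u_1^2+u_2u_3$, $b=v_1^2+v_2v_3$ and $2u_1v_1+u_2v_3+u_3v_2=0$. Put $y=v_2/u_2$ and $z=u_1y-v_1$. These equations express
$u_3,v_2,v_1,v_3$ rationally in $a,y,z,u_1,u_2$. Moreover
\[
z^2-ay^2=v_1^2-y(2u_1v_1+u_3v_2)=v_1^2+yu_2v_3=b. \qedhere
\]
\end{proof}

Let $V=M^4$, and let $Q$ be the subgroup of $(SL_2(\C)\times B)^4$ in which the diagonal entries $(\alpha_j,\beta_j)$ of the four
factors $B$ have the form
\[
(t_1,t_3),\quad (t_2,t_3),\quad (t_2,t_4),\quad (t_1t_4,\,t_2t_3)\qquad \text{with } t_1,\ldots ,t_4\in \C^*.
\]
This is a connected algebraic group of dimension $12+4+4=20$. Denote its Lie algebra by $\Lq$. Then
\[
\Lg_{44}=\Lq\ltimes V^*
\]
is an algebraic Lie algebra of dimension $44$ with Levi subalgebra $\mathfrak{sl}_2(\C)^4$. \\[0.2cm]
For a field $F$ of characteristic different from $2$, let $E_F$ be the function field over $F(x_1,x_2,x_3,x_4)$ of the product of
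the four conics
\begin{equation}\label{conics}
\begin{aligned}
z_1^2-x_1y_1^2 & =x_3, &\qquad z_2^2-x_2y_2^2 & =x_3,\\
z_3^2-x_2y_3^2 & =x_4, & z_4^2-x_1x_4y_4^2 & =x_2x_3.
\end{aligned}
\end{equation}

\begin{lem}\label{field}
The center of $D(\Lg_{44})$ is a rational function field $Z=\C(s_1,\ldots ,s_4)$. For every extension $F$ of $Z$ the ring
$D(\Lg_{44})\otimes_Z F$ is an Ore domain. If $F$ is algebraically closed, its skew field of fractions is
$D(E_F(w_1,\ldots ,w_{12})/F)$.
\end{lem}

\begin{proof}
Let $K=\C(V)$, and let $a_j,b_j,y_j,z_j$ be the above functions on the $j$-th copy of $M$. The $a_j,b_j$ are algebraically independent.
We introduce new generators $x_i,s_i$ of the field which they generate by the following table.
\vspace*{0.3cm}
\begin{center}
\begin{tabular}{c|cccc}
$j$ & $1$ & $2$ & $3$ & $4$ \\[2pt]
\hline
$a_j$ & $x_1$ & $x_2$ & $s_2x_2$ & $s_3x_1x_4$ \\[2pt]
$b_j$ & $x_3$ & $s_1x_3$ & $x_4$ & $s_4x_2x_3$
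\end{tabular}
\end{center}
\vspace*{0.3cm}
The group $Q$ multiplies $x_i$ by $t_i^2$ and fixes $Z=\C(s_1,\ldots ,s_4)$. By Lemma $\ref{block}$, the field $K$ arises from
$Z(x_1,\ldots ,x_4)$ by passing to the function fields of the conics $z_j^2-a_jy_j^2=b_j$, and then adjoining $12$ variables.
So $K/Z$ is a regular extension of transcendence degree $4+4+12=20$. \\[0.2cm]
The module $V$ is \'etale for a Lie algebra containing $\Lq$. Hence the map $K\otimes \Lq\ra \Der_Z(K)$ is injective, and it is bijective
for dimension reasons. By Example $\ref{semi}$ we have $D(\Lg_{44})\cong D(K/Z)$, and the center is $Z$ by Lemma $\ref{twisted}$.
Since $K/Z$ is regular, $D(K/Z)\otimes_Z F$ is an Ore domain with skew field of fractions $D(KF/F)$. If the $s_i$ are squares in $F$,
then rescaling the $y_j$ and $z_j$ turns the four conics into \eqref{conics}.
\end{proof}

\begin{lem}\label{irrational}
The extension $E_F/F$ is not stably rational for any field $F$ of characteristic different from $2$.
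\end{lem}

\begin{proof}
We may assume that $F$ is algebraically closed. Let $E$ be a purely transcendental extension of $E_F$ of finite transcendence degree.
Write $(f,g)$ for the Brauer class of a quaternion algebra. This symbol is symmetric and bimultiplicative, and $(f,f)=0$ because $-1$ is a
square. A $2$-torsion class is {\em unramified} if its residue vanishes at every discrete valuation which is trivial on $F$. Over a purely
transcendental extension of $F$ every unramified class is zero, see \cite{CTO}, section $1$. So it suffices to show that
$\xi=(x_1,x_2)\in \Br(E)$ is nonzero and unramified. \\[0.2cm]
By Witt's theorem, passing to the function field of a conic $z^2-fy^2=g$ annihilates exactly the subgroup of the Brauer group generated
by $(f,g)$, see \cite{GIS}, Theorem $5.4.1$. Hence the kernel of $\Br(F(x_1,\ldots ,x_4))\ra \Br(E)$ is generated by
$(x_1,x_3)$, $(x_2,x_3)$, $(x_2,x_4)$ and
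\[
(x_1x_4,x_2x_3)=(x_1,x_2)+(x_3,x_4)+(x_1,x_3)+(x_2,x_4).
\]
The six classes $(x_i,x_j)$ with $i<j$ are linearly independent over $\Z/2\Z$, as their residues along the coordinate hyperplanes show.
An element of the kernel which involves $(x_1,x_2)$ also involves $(x_3,x_4)$. So in $\Br(E)$ we have
\[
\xi=(x_1,x_2)=(x_3,x_4)\ne 0,\qquad (x_1,x_3)=(x_2,x_3)=0.
\]
Now fix a discrete valuation of $E$ which is trivial on $F$, and let $\widehat E$ be the completion. \\[0.2cm]
{\em Case 1:} Both $x_1$ and $x_2$ have even valuation. Then the residue of $\xi$ is trivial. \\[0.2cm]
{\em Case 2:} Two of the elements $x_1,x_2,x_1x_2$ have odd valuation. Call them $f$ and $g$. We have $\xi=(f,g)$ and
$(f,x_3)=(g,x_3)=0$. Modulo squares, the only norms from the ramified extension $\widehat E(\sqrt f)$ are $1$ and $f$, and
likewise for $g$. So either $x_3$ is a square in $\widehat E$, or $f$, $x_3$ and $g$ have the same square class. In the first case
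$\xi=(x_3,x_4)$ vanishes over $\widehat E$, and in the second case $\xi=(f,g)$ does. Again the residue is trivial.
\end{proof}

The next proposition follows the method of \cite{PRE} and \cite{TIK}. We include a proof of the version that we need.

\begin{prop}\label{modp}
Let $C$ be an \'etale algebra over $\Z[1/N][y_1,\ldots ,y_d]$, such that $C_{\kappa}=C\otimes \kappa$ is a domain for every field $\kappa$
in which $N$ is invertible. Suppose that $D(\Frac (C_F)/F)\cong D_n(F)$ for a field $F$ of characteristic zero. Then for almost all primes
$p$ there is a field $\kappa$ of characteristic $p$ over which $\Frac (C_{\kappa})$ is stably rational.
\end{prop}

\begin{proof}
By generic freeness we may enlarge $N$ so that $C$ is free over $\Z[1/N]$. Let $A=C[\partial_1,\ldots ,\partial_d]$ with
$\partial_i=\partial/\partial y_i$, and let $A'$ be the $n$-th Weyl algebra over $\Z[1/N]$. The latter is a ring of the same kind, with $d=n$.
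We are given an $F$-isomorphism $\phi\colon \Frac (A_F)\ra \Frac (A'_F)$. The images of finite generating sets under $\phi$ and
$\phi^{-1}$ involve only finitely many scalars. So we may assume that $F$ is finite over a rational function field $\Q(t_1,\ldots ,t_m)$. \\[0.2cm]
For $p\nmid N$ extend the $p$-adic Gauss valuation of $\Q(t_1,\ldots ,t_m)$ to $F$. Let $R$ be the valuation ring, $\pi$ a uniformizer
and $\kappa$ the residue field. Since $A_R$ is $R$-free and $A_{\kappa}$ is a noetherian domain, the $\pi$-adic order extends to a
valuation of $\Frac (A_F)$ with residue skew field $\Frac (A_{\kappa})$. A given nonzero element of $F$, and hence of $\Frac (A_F)$,
has valuation zero for almost all $p$. All of this also holds for $A'$. \\[0.2cm]
For almost all $p$, therefore, $\phi$ maps the generators of $A_R$ into the valuation ring of $\Frac (A'_F)$ and induces a homomorphism
\[
\theta\colon A_{\kappa}\ra \Frac (A'_{\kappa}).
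\]
Write each of the $2n$ generators of $A'$ as $\phi(a_1)^{-1}\phi(a_2)$ with $a_1,a_2\in A_F$. For almost all $p$ we have $a_1,a_2\in A_R$,
and $\phi(a_1)$ has valuation zero. Then the image of $\theta$ generates $\Frac (A'_{\kappa})$ as a skew field. We may assume
that the same holds with $A$ and $A'$ interchanged. \\[0.2cm]
The ring $A_{\kappa}$ is a finite module over the central subalgebra
\[
T=\kappa[C^p,\partial_1^p,\ldots ,\partial_d^p],
\]
which is a finitely generated domain of dimension $2d$. The monomials in the $y_i$ and $\partial_i$ with all exponents less than $p$ form a
basis of $\Frac (A_{\kappa})$ over $\Frac (T)$. Taking commutators with the $y_i$ and $\partial_i$ shows that $\Frac (T)$ is the center.
In particular the center of $\Frac (A'_{\kappa})$ is a rational function field over $\kappa$ in $2n$ variables.
Since the image of $\theta$ generates, this center is a finite extension of $\Frac \theta(T)$. Hence $n\le d$, and by symmetry $n=d$.
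It follows that $\theta$ is injective on $T$. Every nonzero ideal of the domain $A_{\kappa}$ meets $T$ nontrivially, by integrality.
So $\theta$ is injective, and it extends to an isomorphism $\Frac (A_{\kappa})\cong \Frac (A'_{\kappa})$. \\[0.2cm]
Comparing centers, we see that $\Frac (T)$ is purely transcendental over $\kappa$. The Frobenius map of $C/pC$ is injective, and its
$\kappa$-linear extension identifies $C_{\kappa}$ with $\kappa[C^p]$. So $T$ is a polynomial ring over $C_{\kappa}$, and the claim follows.
\end{proof}

Putting these results together we obtain the counterexample.

\begin{thm}\label{main}
Let $F$ be any field extension of the center $Z$ of $D(\Lg_{44})$. Then $\Frac (D(\Lg_{44})\otimes_Z F)$ is not stably Weyl.
In particular, the weak Gelfand--Kirillov conjecture is false.
\end{thm}

\begin{proof}
Suppose that this skew field is stably Weyl. This is preserved if we enlarge $F$, so we may assume that $F$ is algebraically closed.
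By Lemma $\ref{field}$, the skew field $D(E_F(w_1,\ldots ,w_m)/F)$ is then a Weyl field for some $m\ge 12$. Let $C$ be the quotient of
$\Z[1/2][x_i^{\pm 1},y_j,z_j^{\pm 1},w_{\ell}]$ by the equations \eqref{conics}. It is \'etale over $\Z[1/2][x_i,y_j,w_{\ell}]$.
For every field $\kappa$ of characteristic different from $2$, the ring $C_{\kappa}$ is flat over $\kappa[x_i,y_j,w_{\ell}]$,
and its generic fiber is the field $E_{\kappa}(w_1,\ldots ,w_m)$. So it is a domain. By Proposition $\ref{modp}$ the extension
$E_{\kappa}/\kappa$ is stably rational for some field $\kappa$ of odd characteristic. This contradicts Lemma $\ref{irrational}$.
\end{proof}

\section{Enveloping fields of algebraic Lie algebras}

In this section we show that the description in Lemma $\ref{field}$ has an analogue for every algebraic Lie algebra.
After Proposition $\ref{reduce}$ it remains to remove a semisimple isotropy algebra. For this we use the theorem of \cite{GK2} in the
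following form.

\begin{thm}[Gelfand, Kirillov]\label{GK}
Let $\Ls$ be a split semisimple Lie algebra over a field of characteristic zero, with Cartan algebra $\Lt$ and Weyl group $W$.
Let $R=\Sym(\Lt)$, and identify the center of $U(\Ls)$ with $R^W$ for the shifted action of $W$. The natural homomorphism from
$U(\Ls)\otimes_{R^W}R$ to the $R$-algebra of twisted differential operators on the open cell of the flag variety
is injective, and it induces an isomorphism of skew fields of fractions.
\end{thm}

The commutative counterpart is the well known fact that the Grothendieck--Springer resolution
$\{(\Lb,f)\mid f\in [\Lb,\Lb]^{\perp}\}$, where $\Lb$ runs through the Borel subalgebras, maps birationally onto
$\Ls^*\times_{\Lt^*/W}\Lt^*$.

\begin{lem}\label{borel}
Let $L$ be an algebroid over $K/\C$ with $\Lh=Ke\oplus \Ls$, where $\Ls$ is semisimple. Denote by $Z$ the center of $D(L)$ and by $Z_0$
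the Poisson center of $P(L)$. Then there is an algebroid $L'$ over a field $K'$ with isotropy algebra $K'e$, such that the common
center $Z'$ of $D(L')$ and $P(L')$ is a finite extension of both $Z$ and $Z_0$, and
\[
D(L')\cong D(L)\otimes_Z Z',\qquad P(L')\cong P(L)\otimes_{Z_0}Z'.
\]
\end{lem}

\begin{proof}
The absolute Galois group of $K$ acts on the Dynkin diagram of $\Ls$. Let $\Gamma$ be its image, and $K_1/K$ the corresponding Galois
extension. Derivations extend uniquely to $K_1$, so $L_1=K_1\otimes_K L$ is an algebroid. The Lie algebra $\Ls_1=K_1\otimes_K \Ls$ is an
inner form of a split one, and it is $L_1$-stable because $\Ls=[\Lh,\Lh]$. Let $\Lt$ be the complex Cartan algebra of its root system,
$W$ the Weyl group and $R=\Sym_{\C}(\Lt)$. The center of $U(\Ls_1)$ is $K_1\otimes R^W$. \\[0.2cm]
Let $K_2$ be the function field of the variety of Borel subalgebras of $\Ls_1$. Let $\Lb\subseteq K_2\otimes \Ls_1$ be the generic Borel
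subalgebra and $\Ln=[\Lb,\Lb]$. Since $\Ls_1$ is an inner form, we have canonically $\Lb/\Ln=K_2\otimes_{\C}\Lt$.
Over a splitting field of $\Ls_1$, the action of an element $x\in L_1$ on $\Ls_1$ is the sum of an inner derivation and the
derivation which applies $\rho(x)$ to the coordinates in a Chevalley basis. Both summands act on the flag variety. Hence $\rho(x)$
extends to a derivation of $K_2$ for which $x$ preserves $\Lb$. This extension is unique, so that it is defined without splitting $\Ls_1$, is
$K_1$-linear in $x$, and respects brackets. The same decomposition shows that $x$ annihilates $\Lt\subseteq \Lb/\Ln$, and that $R^W$
is central in $U(L_1)$. \\[0.2cm]
The algebroid $K_2\otimes_{K_1}L_1$ has isotropy algebra $K_2e\oplus \Lb$, and $\Ln$ is an ideal in it. We divide by $\Ln$ and apply
the construction of Lemma $\ref{abelian}$ to $K_2e\oplus \Lb/\Ln$. This gives an algebroid $L'$ over $K'=\Frac (K_2\otimes_{\C} R)$ with
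isotropy algebra $K'e$, such that $R$ is central in $U(L')$. We obtain a homomorphism
\[
U(L_1)\otimes_{R^W}R\ra U(L').
\]
We claim that it is injective and induces an isomorphism of skew fields of fractions. If we replace $L_1$ by its subalgebroid $K_1e\oplus \Ls_1$,
this follows from Theorem $\ref{GK}$, by passing to a finite Galois splitting field and taking invariants. In general both sides are free modules
over the corresponding algebras for this subalgebroid, with the same basis of ordered monomials in a basis of $L$ modulo $\Lh$.
This proves the claim. \\[0.2cm]
The finite group $\Lambda=W\rtimes \Gamma$ acts on $U(L_1)\otimes_{R^W}R$. Here $W$ acts only on $R$, while $\Gamma$ acts on $K_1$, and on $R$
by diagram automorphisms. The ring of invariants is $U(L)$, so that $D(L')^{\Lambda}=D(L)$. The action on $R$ is faithful, and hence so is
the action on the center $Z'$. By Galois descent, $D(L')=D(L)\otimes_{(Z')^{\Lambda}}Z'$, and comparing centers gives $(Z')^{\Lambda}=Z$.
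The same argument applies to $P(L')$, with the unshifted action of $W$ and the commutative counterpart of Theorem $\ref{GK}$.
The centers of $D(L')$ and $P(L')$ agree by Lemma $\ref{twisted}$.
\end{proof}

Let $\Lg$ be the Lie algebra of a connected complex linear algebraic group $G$. The Poisson center of $\C(\Lg^*)$ is $Z_0=\C(\Lg^*)^G$.
Let $F$ be its algebraic closure. By Rosenlicht's theorem, $\C(\Lg^*)\otimes_{Z_0}F$ is the function field of a coadjoint orbit $\CO$ of
$G_F$. We call $\CO$ the {\em generic coadjoint orbit}.

\begin{thm}\label{general}
Let $\Lg$ be a complex algebraic Lie algebra with generic coadjoint orbit $\CO$ over $F$, and let $Z$ be the center of $D(\Lg)$.
Then $F$ can be identified with the algebraic closure of $Z$ in such a way that
\[
D(\Lg)\otimes_Z F\cong D(E/F)
\]
for a field $E$ with $F\subseteq E\subseteq F(\CO)$, over which $F(\CO)$ is purely transcendental. In particular $E$ is unirational over $F$.
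\end{thm}

\begin{proof}
Apply Proposition $\ref{reduce}$ and then Lemma $\ref{borel}$ to $\Lg\oplus \C e$. We identify $F$ with the algebraic closure of $Z'$.
By Lemma $\ref{twisted}$ the ring $E=K'\otimes_{Z'}F$ is a field, and $L''=L'\otimes_{Z'}F$ is an algebroid over $E/F$ with isotropy algebra
$Ee$. We have
\[
D(L'')\cong D(\Lg)\otimes_Z F,\qquad P(L'')\cong F(\CO).
\]
So $F(\CO)$ is purely transcendental over $E$, and $P(L'')$ is nondegenerate over $F$. Its symplectic form is the Kirillov--Kostant form
$\om$ of $\CO=G_F\cdot f$. Up to sign, the pullback of $\om$ to $G_F$ is the differential of the left-invariant $1$-form $f$. Restrict this
equation to a subvariety of $G_F$ which is generically finite and dominant over $\CO$, and take the trace. We find that $\om$ is exact.
Lemma $\ref{twisted}$ now gives $D(L'')\cong D(E/F)$. Finally $E$ is a subfield of the rational function field $F(G)$.
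\end{proof}

\begin{cor}
If the generic coadjoint orbit of a complex algebraic Lie algebra $\Lg$ is stably rational, then $D(\Lg)$ becomes stably Weyl after a
finite extension of its center.
\end{cor}

\begin{proof}
The field $E$ of Theorem $\ref{general}$ is then stably rational over $F$, so that $D(E/F)$ is stably Weyl. The isomorphism and its inverse
involve only finitely many elements of $F$.
\end{proof}

The construction of $\Lg_{44}$ depends on the characters $t_1,\ldots ,t_4$ of $Q$. We do not know whether the weak Gelfand--Kirillov
conjecture holds for perfect Lie algebras, or at least for the disemisimple Lie algebras of \cite{BUM}.

\begin{thebibliography}{99}

\bibitem{AO1} J. Alev, A. I. Ooms, M. Van den Bergh: {\em A class of counterexamples to the Gel'fand--Kirillov conjecture}.
Trans. Amer. Math. Soc. \textbf{348} (1996), 1709--1716.

\bibitem{AO2} J. Alev, A. I. Ooms, M. Van den Bergh: {\em The Gelfand--Kirillov conjecture for Lie algebras of dimension at most eight}.
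J. Algebra \textbf{227} (2000), 549--581.

\bibitem{BOG} F. A. Bogomolov: {\em The Brauer group of quotient spaces by linear group actions}.
Math. USSR Izv. \textbf{30} (1988), 455--485.

\bibitem{BGR} W. Borho, P. Gabriel, R. Rentschler: {\em Primideale in Einh\"ullenden aufl\"osbarer Lie-Algebren}.
Lecture Notes in Math. \textbf{357}, Springer (1973).

\bibitem{BGM} D. Burde, W. Globke, A. Minchenko: {\em \'Etale representations for reductive algebraic groups with factors $Sp_n$ or $SO_n$}.
arXiv:1706.08735.

\bibitem{BUM} D. Burde, W. A. Moens: {\em Semisimple decompositions of Lie algebras and prehomogeneous modules}.
arXiv preprint (2022).

\bibitem{CTO} J.-L. Colliot-Th\'el\`ene, M. Ojanguren: {\em Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple
d'Artin et Mumford}. Invent. Math. \textbf{97} (1989), 141--158.

\bibitem{GK1} I. M. Gelfand, A. A. Kirillov: {\em Sur les corps li\'es aux alg\`ebres enveloppantes des alg\`ebres de Lie}.
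Publ. Math. IH\'ES \textbf{31} (1966), 5--19.

\bibitem{GK2} I. M. Gelfand, A. A. Kirillov: {\em The structure of the Lie field connected with a split semisimple Lie algebra}.
Funct. Anal. Appl. \textbf{3} (1969), 6--21.

\bibitem{GIS} P. Gille, T. Szamuely: {\em Central simple algebras and Galois cohomology}. Cambridge University Press (2006).

\bibitem{JOS} A. Joseph: {\em Proof of the Gelfand--Kirillov conjecture for solvable Lie algebras}.
Proc. Amer. Math. Soc. \textbf{45} (1974), 1--10.

\bibitem{MCC} J. C. McConnell: {\em Representations of solvable Lie algebras and the Gelfand--Kirillov conjecture}.
Proc. London Math. Soc. \textbf{29} (1974), 453--484.

\bibitem{NGH} Nghiem Xuan Hai: {\em R\'eduction de produits semi-directs et conjecture de Gelfand et Kirillov}.
Bull. Soc. Math. France \textbf{107} (1979), 241--267.

\bibitem{OOM} A. I. Ooms: {\em The Gelfand--Kirillov conjecture for semi-direct products of Lie algebras}.
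J. Algebra \textbf{305} (2006), 901--911.

\bibitem{PRE} A. Premet: {\em Modular Lie algebras and the Gelfand--Kirillov conjecture}. Invent. Math. \textbf{181} (2010), 395--420.

\bibitem{RIN} G. S. Rinehart: {\em Differential forms on general commutative algebras}.
Trans. Amer. Math. Soc. \textbf{108} (1963), 195--222.

\bibitem{SAD} S. T. Sadetov: {\em A proof of the Mishchenko--Fomenko conjecture}. Dokl. Math. \textbf{70} (2004).

\bibitem{SAL} D. J. Saltman: {\em Noether's problem over an algebraically closed field}. Invent. Math. \textbf{77} (1984), 71--84.

\bibitem{TIK} A. Tikaradze: {\em The noncommutative Noether's problem is almost equivalent to the classical Noether's problem}.
Adv. Math. \textbf{396} (2022).

\bibitem{YAK} O. Yakimova: {\em Commutative subalgebras of $U(\Lq)$ of maximal transcendence degree}.
Math. Res. Lett. \textbf{28} (2021).

\end{thebibliography}

\end{document}
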